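\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[margin=3cm,a4paper]{geometry}

\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\av}[1]{\big[#1\big]_\mu}
\newcommand{\Av}[1]{\Big[#1\Big]_\mu}
\newcommand{\les}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Radial 3D Gross-Pitaevskii equation]{Large data scattering for the radial 3D Gross-Pitaevskii equation}
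\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every radial finite energy solution of the 3D Gross-Pitaevskii equation scatters, as conjectured by Guo, Hani and Nakanishi. The wave operators are homeomorphisms onto the whole radial energy space. The main tool is a higher order virial identity whose sign does not depend on the size of the solution.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main results}
We are concerned with large solutions of the Gross-Pitaevskii (GP) equation
\begin{equation}\label{eq:GP}
i\psi_t+\De\psi=(|\psi|^2-1)\psi,\qquad \psi:\R^{1+3}\to\C,\qquad \lim_{|x|\to\infty}\psi=1,
\end{equation}
which models disturbances of a superfluid at rest. Throughout the paper we write
\[
\psi=1+u,\quad u=u_1+iu_2,\quad \eta=|\psi|^2-1=2u_1+|u|^2,\quad W=\eta\psi,
\]
so that \eqref{eq:GP} reads
\begin{equation}\label{eq:u}
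iu_t+\De u=W,\qquad u(0)=u_0.
\end{equation}
The energy, the energy space and its complete metric are
\begin{gather*}
E(u)=\int_{\R^3}|\na u|^2+\frac{\eta^2}2\,dx,\qquad
\E=\{u\in\dot H^1(\R^3):\eta(u)\in L^2(\R^3)\},\\
d_\E(u,\wt u)^2=\norm{\na(u-\wt u)}_{L^2}^2+\frac12\norm{\eta(u)-\eta(\wt u)}_{L^2}^2 .
\end{gather*}
By a theorem of G\'erard \cite{Gerard}, each $u_0\in\E$ generates a unique solution $u\in C(\R;\E)$, and its energy is conserved. The linearization at $u=0$ is $iv_t=Hv$, where
\[
v=u_1+iUu_2,\qquad U=\sqrt{-\De(2-\De)^{-1}},\qquad H=\sqrt{-\De(2-\De)}.
\]

For the defocusing cubic Schr\"odinger equation with zero boundary condition, scattering of large solutions has long been known \cite{LS,GV}. For \eqref{eq:GP} it is false in general, since there are finite energy travelling waves of every speed $0<c<\sqrt2$ \cite{Maris}. Their energies are bounded away from zero \cite{BGS}. Gustafson, Nakanishi and Tsai developed a scattering theory in \cite{GNT1,GNT2,GNT3}. In three dimensions they proved scattering for data which are small in a weighted space. They also showed that every linear wave in $H^1$ is the asymptotic profile of at least one solution, leaving its uniqueness open. Killip, Murphy and Visan \cite{KMV1,KMV2} obtained related results for the cubic-quintic equation. Guo, Hani and Nakanishi \cite{GHN} replaced the weight by angular regularity, and so proved scattering for radial data of small energy. As no travelling wave is radial, they conjectured \cite[Section 1.1]{GHN} that the smallness assumption can be dropped for radial data.

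The obstacle has been the lack of a monotone quantity. The usual virial identity becomes
\[
\frac d{dt}\int x\cdot\im(\bar u\na u)\,dx=2\int|\na u|^2dx+\frac32\int\eta|u|^2dx,
\]
and the right side is negative when $\psi$ has a large cavity with a thin boundary. This reflects the dynamics, since the surrounding pressure makes a cavity collapse. One has to exclude that the fluid collapses and rebounds forever.

We prove the conjecture. Let $\E_\rad$ and $H^1_\rad$ be the sets of radial functions in $\E$ and $H^1(\R^3)$, and let, as in \cite{GHN},
\[
T(u)=u_1+(2-\De)^{-1}u_2^2+iUu_2 .
\]

\begin{thm}\label{thm:main}
Let $u_0\in\E_\rad$ with $E(u_0)\le E_0$, where $E_0<\infty$ is arbitrary. Then the solution of \eqref{eq:u} satisfies
\begin{equation}\label{eq:bound}
\norm{\na u}_{L^3(\R^{1+3})}+\norm{\eta}_{L^3(\R^{1+3})}\le C(E_0),
\end{equation}
and there are $\phi_\pm\in H^1_\rad$ such that
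\begin{equation}\label{eq:scat}
\lim_{t\to\pm\infty}\norm{T(u(t))-e^{-itH}\phi_\pm}_{H^1}=0,\qquad
E(u_0)=\norm{\sqrt{2-\De}\,\phi_\pm}_{L^2}^2 .
\end{equation}
\end{thm}

The asymptotic states parametrize all radial solutions.

\begin{thm}\label{thm:wave}
The maps $\Omega_\pm:u_0\mapsto\phi_\pm$ are bijections from $\E_\rad$ onto $H^1_\rad$. If $E(u_0),E(\wt u_0)\le E_0$, then
\begin{equation}\label{eq:bilip}
C(E_0)^{-1}d_\E(u_0,\wt u_0)\le\norm{\Omega_\pm u_0-\Omega_\pm\wt u_0}_{H^1}\le C(E_0)\,d_\E(u_0,\wt u_0).
\end{equation}
\end{thm}

\begin{rem}\label{rem:intro}
The proof also gives $d_\E(u(t),T^{-1}(e^{-itH}\phi_\pm))\to0$ and $\norm{u_1(t)^2}_{L^2}\to0$. Hence $T(u)$ may be replaced in \eqref{eq:scat} by the transform $u_1+(2-\De)^{-1}|u|^2+iUu_2$ of \cite{GNT3}. In the introduction of \cite{GNT3}, scattering and the homeomorphism property are conjectured below the least energy of travelling waves. Our theorems give both for radial data, with no threshold. We do not treat non-radial data. The constant $C(E_0)$ comes from a compactness argument and is not explicit.
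\end{rem}

The proof has three ingredients.

(1) The first is a virial identity with two more derivatives than the usual one. For radial solutions which are regular and decay fast enough,
\begin{equation}\label{eq:key}
\begin{split}
&\frac d{dt}\int|x|^2\Big(\im(\bar\psi_r\psi_{rr})+\frac32\eta\im(\bar\psi\psi_r)\Big)dx\\
&\qquad=\int|x|\Big(4\Big|\De\psi-\frac34\eta\psi\Big|^2+\frac14\eta^2(3-\eta)\Big)dx .
\end{split}
\end{equation}
We show that the right side is at least $\frac34\int|x|\eta^2dx$, however large $\eta$ is and whether or not $\psi$ vanishes. The density on the left belongs to the conservation laws of the integrable one-dimensional equation \cite{ZS,BGSS}. In three dimensions a weight $a(r)$ in front of this density produces the term $\frac32(a'-2a/r)(\im\bar\psi\psi_r)^2$. This term has the wrong sign for the Morawetz weight $a=1$ and the virial weight $a=r$, and it vanishes for $a=r^2$. See Section \ref{sec:vir}.

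(2) A finite energy solution has neither the regularity nor the decay required in \eqref{eq:key}. We therefore apply the identity to invariant measures. The flow is continuous on a ball of $\E_\rad$ with the weak topology, which is compact. A positive commutator argument, in the spirit of \cite{Mourre}, shows that $\norm{\De u}_{L^2}^2$ is integrable for every invariant probability measure. In place of decay we use a weight of linear growth and cancel the resulting bad term by a nonlocal correction. We conclude that the only invariant probability measure is the Dirac mass at $u=0$. See Section \ref{sec:inv}. That scattering excludes nontrivial invariant measures was observed for the nonlinear Schr\"odinger equation in \cite{BT}. We argue in the opposite direction.

(3) It follows that every solution is small on some long time intervals. To deduce scattering we split the Duhamel integral into the recent and the distant past, following Tao \cite{Tao} and Dodson and Murphy \cite{DM}. This requires estimates which are subcritical at both high and low frequencies, whereas the normal form of \cite{GHN} contains terms which are critical at low frequency. We use instead a second order equation for $u$ itself, whose nonlinearity is quadratic in $(\eta,\na u)$. It is of Boussinesq type, an analogy already pointed out in \cite{GNT3}. The linear estimates we need are the radial Strichartz estimates of \cite{GHN}. See Sections \ref{sec:second} and \ref{sec:proof}.

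\subsection{Notations and definitions}
We fix $E_0<\infty$ and put
\[
K=\{u\in\E_\rad:E(u)\le E_0\}.
\]
Implicit constants in $\les$ and $\sim$ may depend on $E_0$. We set $r=|x|$, $\jb{a}=(2+|a|^2)^{1/2}$ and $D=\sqrt{-\De}$, so that $U=D\jb D^{-1}$ and $H=D\jb D$. The norm of $L^\ell(\R^3)$ is $\norm{\cdot}_\ell$, and $H^s_\ell=\jb D^{-s}L^\ell$. The space $\dot H^1$ consists of the functions in $L^6$ with gradient in $L^2$. For a time interval $I$ we abbreviate $L^\ell_I=L^\ell(I\times\R^3)$. The Littlewood-Paley projector $P_k$, $k\in\Z$, has the smooth symbol $\chi_k(|\xi|)=\chi_0(2^{-k}|\xi|)$, supported in $2^{k-1}\le|\xi|\le2^{k+1}$.

If two functions $u,\wt u$ are given and $X$ is an expression in $u$, then $\wt X=X(\wt u)$ and $\de X=X-\wt X$. By the H\"older and Sobolev inequalities,
\begin{equation}\label{eq:prod}
\norm{hv}_{H^{-1}_\ell}\les\norm{h}_{L^3+L^\infty}\norm{v}_\ell,\qquad \ell=2,3 .
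\end{equation}
We will use this together with $L^6\subset L^3+L^\infty$.

\section{Second order form of the equation}\label{sec:second}

\subsection{The flow on an energy ball}
For $u\in K$ we have
\begin{equation}\label{eq:basic}
\norm u_6+\norm\eta_2+\norm\eta_3+\norm W_2\les1,\qquad |u|\les r^{-1/2},\qquad|\eta|\les r^{-1}.
\end{equation}
The first bound follows from $|\eta|^3\les\eta^2+|u|^6$ and $|W|^2=\eta^2+\eta^3$. The second is the radial Sobolev inequality, and it implies the third for $r\le1$. For $r\ge1$ we have $|\eta_r|\les|u_r|$, so $r^2\eta(r)^2\le2\int_r^\infty|\eta\eta_s|s^2ds\les1$.

On bounded subsets of $\dot H^1$, H\"older's inequality gives $\norm{\na\de W}_{L^2+L^{6/5}}\les\norm{\na\de u}_2$. Let $u,\wt u$ be distribution solutions of \eqref{eq:u} which are bounded in $\dot H^1$ on an interval $I\ni t_0$ with $|I|\le1$. The endpoint Strichartz estimate for $e^{it\De}$ \cite{KT}, applied on short subintervals, yields
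\begin{equation}\label{eq:loc}
\norm{\na\de u}_{L^\infty(I;L^2)\cap L^2(I;L^6)}\les\norm{\na\de u(t_0)}_2 ,
\end{equation}
with a constant depending on the $\dot H^1$ bound. Thus solutions are unique in $L^\infty_t\dot H^1$, and radial symmetry is preserved. Take $\wt u=0$ and use $\norm u_\infty^2\les\norm u_6\norm{\na u}_6$. For solutions in $K$ and $|I|\le1$ we obtain
\begin{equation}\label{eq:m}
\int_Im(u(t))^4dt\les1,\qquad m(u):=1+\norm u_\infty+\norm{\na u}_3 .
\end{equation}

Higher regularity persists. Indeed, for an integer $k\ge1$ the space $X^k=\dot H^1\cap\dot H^{k+1}\subset L^\infty$ is an algebra on which $e^{it\De}$ is unitary, so \eqref{eq:u} is locally well-posed in $X^k$. The estimate $\norm W_{X^k}\les(1+\norm u_\infty)^2\norm u_{X^k}$, \eqref{eq:m} and Gronwall's inequality show that data in $K\cap X^k$ give solutions in $C(\R;X^k)$. These depend continuously on the data in $X^k$, locally uniformly in time. We call a solution \emph{smooth} if it lies in $C(\R;X^k)$ for all $k$. Radial mollifications of $u_0$ differ from $u_0$ by $o(1)$ in $H^1$, so they converge in $\E$. They also converge in $X^1$ if $u_0\in X^1$. This lets us approximate any solution by smooth ones.

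From now on $K$ carries the weak topology of $\dot H^1$, and $\Phi_t:K\to K$ is the flow.

\begin{lem}\label{lem:weak}
The space $K$ is compact and metrizable. If $u^{(n)}\wto u$ in $K$, then $\eta^{(n)}\wto\eta$ and $W^{(n)}\wto W$ in $L^2$. The map $\Phi:\R\times K\to K$ is continuous.
\end{lem}

\begin{proof}
Weak convergence in $\dot H^1$ implies strong convergence in $L^\ell_{\rm loc}$ for $\ell<6$. With \eqref{eq:basic} this gives the weak convergence of $\eta^{(n)}$ and $W^{(n)}$. It also shows that $K$ is weakly closed in a ball of $\dot H^1$, hence compact and metrizable.

Let $u^{(n)}$ be solutions with $u^{(n)}(0)\wto u_0$ in $K$. Since $\norm{\p_tu^{(n)}}_{H^{-1}}\les1$, the Arzel\`a-Ascoli theorem shows that they are precompact in $C(I;K)$ for every compact interval $I\ni0$. Each limit is a distribution solution with data $u_0$ which is bounded in $\dot H^1$. By \eqref{eq:loc} it equals $\Phi_tu_0$.
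\end{proof}

\subsection{The second order equation}

\begin{lem}\label{lem:second}
Every solution in $K$ satisfies $u_{tt}+H^2u=F$ in distributions, where
\begin{equation}\label{eq:F}
F=\dv A+B,\qquad A=4\eta\na u,\qquad B=-2\na\eta\cdot\na u+(2|\na u|^2-\eta^2)\psi .
\end{equation}
\end{lem}

\begin{proof}
Let $u$ be smooth. Differentiating $\psi_t=i(\De-\eta)\psi$, we get
\[
\psi_{tt}=-(\De-\eta)^2\psi-i\eta_t\psi
=-\De^2\psi+2\eta\De\psi+2\na\eta\cdot\na\psi-\eta^2\psi+(\De\eta-i\eta_t)\psi .
\]
Since $\eta_t=-2\im(\bar\psi\De\psi)$, we have $\De\eta-i\eta_t=2|\na\psi|^2+2\bar\psi\De\psi$. Using $|\psi|^2=1+\eta$ we find
\[
\psi_{tt}+\De^2\psi-2\De\psi=4\eta\De\psi+2\na\eta\cdot\na\psi+(2|\na\psi|^2-\eta^2)\psi=F .
\]
In general we approximate by smooth solutions. By \eqref{eq:loc} they converge in $L^\infty_t\dot H^1\cap L^4_tL^\infty_x$ locally in time, so $A$ and $B$ converge in $L^1_{\rm loc}(\R^{1+3})$.
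\end{proof}

We rewrite this as a first order system. For $u\in K$ let $\dot u=\dot u_1+i\dot u_2:=i(\De u-W)$, and write $F=F_1+iF_2$, with $\dot u_j$ and $F_j$ real. Define the radial $\C^2$-valued functions $w=(w_1,w_2)$ and $f=(f_1,f_2)$ by
\begin{equation}\label{eq:w}
w_j=Du_j+i\jb D^{-1}\dot u_j,\qquad f_j=\jb D^{-1}F_j .
\end{equation}
Along a solution, Lemma \ref{lem:second} says that $iw_t-Hw=-f$. The estimates below give $w\in C(\R;L^2)$ and $f\in L^2_{\rm loc}(\R;L^2)$, so
\begin{equation}\label{eq:duh}
w(t)=e^{-i(t-t_0)H}w(t_0)+i\int_{t_0}^te^{-i(t-s)H}f(s)\,ds .
\end{equation}

\subsection{Linear and nonlinear estimates}

\begin{lem}[Linear estimates]\label{lem:lin}
For radial $\phi$ and $k\in\Z$,
\begin{gather}
\norm{e^{-itH}P_k\phi}_{L^3_\R}\les2^{-|k|/8}\norm\phi_2,\qquad
\norm{e^{-itH}P_k\phi}_{L^{20/7}_\R}\les\norm\phi_2,\label{eq:str}\\
\norm{e^{-itH}P_k\phi}_\infty\le C_k|t|^{-3/2}\norm\phi_1.\label{eq:disp}
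\end{gather}
If $h$ is radial, $t_0\in I$ and $v(t)=\int_{t_0}^te^{-i(t-s)H}h(s)ds$, then
\begin{equation}\label{eq:inh}
\norm v_{L^\infty(I;L^2)}+\norm v_{L^3_I}+\sup_k2^{|k|/8}\norm{P_kv}_{L^3_I}\les\norm h_{L^{3/2}_I}.
\end{equation}
\end{lem}

\begin{proof}
For radial $\phi$, \cite[Lemma 3.1]{GHN} with the spatial exponents $4$ and $7/2$ gives
\[
\norm{e^{-itH}P_k\phi}_{L^2_tL^4_x}\les\jb k2^{-|k|/4}\norm\phi_2,\qquad
\norm{e^{-itH}P_k\phi}_{L^2_tL^{7/2}_x}\les\norm\phi_2 .
\]
Interpolation with the $L^\infty_tL^2_x$ bound, with weights $2/3$ and $7/10$ respectively, gives \eqref{eq:str}. The dispersive estimate \eqref{eq:disp} is in \cite{GNT1} and \cite[Lemma 2.1]{GNT3}. Summing over $k$ we get $\norm{e^{-itH}\phi}_{L^3_\R}\les\norm\phi_2$. Now \eqref{eq:inh} follows from duality and the Christ-Kiselev lemma \cite{CK}.
\end{proof}

The next lemma shows that $w$ controls $\eta$, even if $\psi$ vanishes on a large set.

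\begin{lem}[Nonlinear estimates]\label{lem:nl}
Let $u,\wt u\in K$ and $\Lambda=\norm w_3+\norm{\wt w}_3$. Then
\begin{gather}
\norm{\de w}_2\sim d_\E(u,\wt u),\label{eq:dist}\\
\norm{\na u}_3+\norm\eta_3\les\norm w_3\les1+\norm{\na u}_3,\label{eq:w3}\\
\norm f_{3/2}\les\norm w_3^2,\qquad
\norm{\de f}_{3/2}\les\Lambda\norm{\de w}_3+\Lambda^2\norm{\de w}_2.\label{eq:f}
\end{gather}
\end{lem}

\begin{proof}
Let $\ell\in\{2,3\}$. Taking real and imaginary parts in \eqref{eq:w}, we see that
\begin{equation}\label{eq:wl}
\norm{\de w}_\ell\sim\norm{\na\de u}_\ell+\norm{\de W}_{H^{-1}_\ell}.
\end{equation}
As $W$ is bounded in $L^2\subset H^{-1}_3$, this gives $\norm w_2\les1$ and the upper bound in \eqref{eq:w3}. Put
\[
\sigma_\ell=\norm{\de w}_\ell+(\norm w_\ell+\norm{\wt w}_\ell)\norm{\de w}_2 .
\]
Let $P$ be a polynomial in $(u_1,u_2)$ of degree at most three, with differential $P'$. In $L^3+L^\infty$, the function $P'$ is bounded and $\de P'$ is $O(\norm{\de u}_6)$, hence $O(\norm{\de w}_2)$. Applying \eqref{eq:prod} to $\na\de P=P'\na\de u+(\de P')\na\wt u$, we obtain
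\begin{equation}\label{eq:P}
\norm{\de P}_\ell\les\norm{\de P}_{H^{-1}_\ell}+\norm{\na\de P}_{H^{-1}_\ell}\les\norm{\de P}_{H^{-1}_\ell}+\sigma_\ell .
\end{equation}
With $P=W$ this yields $\norm{\de W}_\ell\les\sigma_\ell$. With $1/\ell_*=1/\ell+1/3$, the Sobolev and H\"older inequalities give $\norm{\de(u^3)}_\ell\les\norm{\na\de(u^3)}_{\ell_*}\les\sigma_\ell$. Applied to the pair $(\wt u,0)$, these two bounds give $\norm{\wt W}_\ell+\norm{\wt u^3}_\ell\les\norm{\wt w}_\ell$.

Since $W=\eta(1+u)$, we have $\eta=(1-u+u^2)W-\eta u^3$. Therefore
\[
\de\eta=(1-u+u^2)\,\de W+\de(u^2-u)\,\wt W-\eta\,\de(u^3)-(\de\eta)\,\wt u^3 .
\]
In each term we put the first factor in $L^3+L^\infty$ and the second in $L^\ell$. Here we use $\norm{\de\eta}_{L^3+L^\infty}\les\norm{\de u}_6$. By \eqref{eq:prod} we get $\norm{\de\eta}_{H^{-1}_\ell}\les\sigma_\ell$, and then \eqref{eq:P} gives
\begin{equation}\label{eq:deta}
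\norm{\na\de u}_\ell+\norm{\de\eta}_\ell\les\sigma_\ell .
\end{equation}
The case $\ell=3$, $\wt u=0$ completes \eqref{eq:w3}. The case $\ell=2$ gives $d_\E(u,\wt u)\les\norm{\de w}_2$. The reverse inequality follows from \eqref{eq:wl}, \eqref{eq:prod} and $\de W=\psi\,\de\eta+\wt\eta\,\de u$.

Finally, by Sobolev embedding,
\[
\norm{\de f}_{3/2}\les\norm{\de A}_{3/2}+\norm{\de B}_{L^{3/2}+L^{6/5}}.
\]
Since $\na\eta=2\re(\bar\psi\na u)$, both $A$ and $B$ are quadratic forms in $(\eta,\na u_1,\na u_2)$. The coefficients are constant for $A$ and affine in $(u_1,u_2)$ for $B$. By H\"older's inequality, \eqref{eq:w3} and \eqref{eq:deta}, the right side is $\les\Lambda\sigma_3+\Lambda^2\norm{\de u}_6$. This is the second bound in \eqref{eq:f}, and $\wt u=0$ gives the first.
\end{proof}

By \eqref{eq:m}, \eqref{eq:w3} and \eqref{eq:f}, every solution in $K$ satisfies
\begin{equation}\label{eq:locw}
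\norm w_{L^3_I}^3+\norm f_{L^{3/2}_I}^{3/2}\les1+|I| .
\end{equation}
Radial symmetry also gives one power of decay for the nonlinearity.

\begin{lem}[Weighted estimate]\label{lem:weight}
For $u\in K$ with $m=m(u)<\infty$ we have
\[
\norm A_1+\norm B_1\les m,\qquad \norm{\jb xf}_2\les m^2 .
\]
\end{lem}

\begin{proof}
We have $|B|\les m(|\na u|^2+\eta^2)$. Hence \eqref{eq:basic} gives the first bound, as well as
\[
\norm A_2\les m^2,\qquad\norm{|x|A}_2\les1,\qquad\norm B_{6/5}\les m^2 .
\]
Thus $F$ and $x_l\dv A=\dv(x_lA)-A_l$ are $O(m^2)$ in $H^{-1}$, for $l=1,2,3$. Every $h\in H^1(\R^3)$, radial or not, satisfies $r^2\int_{S^2}|h(r\sigma)|^2d\sigma\le2\norm h_2\norm{\na h}_2$. As $B$ is radial,
\[
\Big|\int x_lBh\,dx\Big|\les\norm B_1\sup_{r>0}r\norm{h(r\,\cdot)}_{L^2(S^2)}\les m\norm h_{H^1}.
\]
So $\norm F_{H^{-1}}+\norm{x_lF}_{H^{-1}}\les m^2$. The commutator $[x_l,\jb D^{-1}]$ is a Fourier multiplier of size $O(\jb\xi^{-2})$, and the second bound follows.
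\end{proof}

\section{Higher order virial identity}\label{sec:vir}

In this section all functions are radial, and integrals in $dx$ are over $\R^3$. Let $\p_*=\p_r+2/r$. Then $\De=\p_*\p_r$, and $-\p_*$ is the formal adjoint of $\p_r$. For $u\in K\cap X^1$ define
\[
p=\im(\bar\psi\psi_r),\qquad q=\im(\bar\psi_r\psi_{rr})=\im(\bar\psi_r\De\psi),\qquad
g(r)=\frac1{r^2}\int_0^r\eta(s)s^2ds,
\]
and
\begin{equation}\label{eq:Q}
\begin{split}
Q&=2|\De\psi|^2+3\eta|\psi_r|^2-\frac32\eta\De\eta+\frac32\eta^2+\eta^3\\
&=2\Big|\De\psi-\frac34\eta\psi\Big|^2+\frac38\eta^2-\frac18\eta^3 .
\end{split}
\end{equation}
The two expressions agree because $\De\eta=2|\psi_r|^2+2\re(\bar\psi\De\psi)$ and $|\psi|^2=1+\eta$.

We consider weights $a(r)=r^2h(r)$ with $h$ real and smooth on $[0,\infty)$, and always write
\[
b=\frac{2a}r-a'=-r^2h' .
\]
The virial functional is
\[
M_a(u)=\int a\Big(q+\frac32\eta p\Big)-\frac34\,bgp\,dx .
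\]

\begin{lem}[Virial identity]\label{lem:vir}
Let $a$ have bounded support and $u_0\in K\cap X^1$. Then
\begin{equation}\label{eq:vir}
\frac d{dt}M_a(u(t))=\int a'Q-\frac34b'g\eta+R_a\,dx,
\end{equation}
where
\begin{align*}
R_a={}&\Big(b''+\frac12a'''-\frac32(bg)_r\Big)|\psi_r|^2\\
&+\Big(\frac18b\eta-\frac38b'g-\frac3{16}\De b\Big)\eta^2-\frac38(b'g)_r\eta_r .
\end{align*}
\end{lem}

For $a=r^2$ we have $b=0$ and $R_a=0$, and \eqref{eq:vir} formally reduces to \eqref{eq:key}.

\begin{proof}
Both $M_a$ and the right side of \eqref{eq:vir} are continuous in the norm of $X^1$, so we may assume that $u$ is smooth. Then $\psi_r,\eta_r,p,g$ are $O(r)$ and $a,b$ are $O(r^2)$ at the origin, and no boundary terms appear below.

If $i\varphi_t+\De\varphi=G$ for $r>0$, the local momentum identity reads
\begin{equation}\label{eq:mom}
\p_t\im(\bar\varphi\varphi_r)=\frac12\p_r\De|\varphi|^2-2\p_*|\varphi_r|^2+\re(G\bar\varphi_r-G_r\bar\varphi).
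\end{equation}
The case $\varphi=\psi$, $G=\eta\psi$, together with the conservation of mass, gives
\begin{equation}\label{eq:pt}
p_t=\frac12\p_r\De\eta-2\p_*|\psi_r|^2-(1+\eta)\eta_r,\qquad\eta_t=-2\p_*p,\qquad g_t=-2p .
\end{equation}
For $\varphi=\psi_r$ we have $G=(2r^{-2}+\eta)\psi_r+\eta_r\psi$. The first part of $G$ contributes $(4r^{-3}-\eta_r)|\psi_r|^2$ to \eqref{eq:mom}. The second contributes
\[
\eta_r\re(\psi\bar\psi_{rr})-\eta_{rr}\re(\psi\bar\psi_r)-\eta_r|\psi_r|^2=-2\eta_r|\psi_r|^2,
\]
because $\re(\psi\bar\psi_r)=\eta_r/2$ and $\re(\psi\bar\psi_{rr})=\eta_{rr}/2-|\psi_r|^2$. Hence
\begin{equation}\label{eq:qt}
q_t=\frac12\p_r\De|\psi_r|^2-2\p_*|\psi_{rr}|^2+\frac4{r^3}|\psi_r|^2-3\eta_r|\psi_r|^2 .
\end{equation}

{\bf Step 1:} the term $aq$. By \eqref{eq:qt},
\[
\frac d{dt}\int aq\,dx=\int2a'|\psi_{rr}|^2+\Big(\frac{4a}{r^3}-\frac12\De\p_*a-3a\eta_r\Big)|\psi_r|^2dx .
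\]
Expanding $|\De\psi|^2$ and integrating the cross term by parts, we have
\[
\int a'|\psi_{rr}|^2dx=\int a'|\De\psi|^2+\Big(\frac{2a''}r-\frac{2a'}{r^2}\Big)|\psi_r|^2dx .
\]
Moreover $\De\p_*a=a'''+4a''/r$ and $b''=-a'''+2a''/r-4a'/r^2+4a/r^3$. Thus
\begin{equation}\label{eq:I}
\frac d{dt}\int aq\,dx=\int2a'|\De\psi|^2+\Big(b''+\frac12a'''-3a\eta_r\Big)|\psi_r|^2dx .
\end{equation}

{\bf Step 2:} the term $a\eta p$. We use $\p_*a=2a'+b$ and the identity $2\int av\p_*v\,dx=\int bv^2dx$ for real $v$. With $v=p$ and $v=\eta_r$, these give $\int a\eta_tp\,dx=-\int bp^2dx$ and
\[
\int a\eta\,\p_r\De\eta\,dx=-\int(2a'+b)\eta\De\eta+\frac12b\eta_r^2\,dx .
\]
By \eqref{eq:pt} we obtain
\begin{equation}\label{eq:II}
\begin{split}
\frac d{dt}\int a\eta p\,dx=\int&-bp^2+2(a\eta)_r|\psi_r|^2-\frac14b\eta_r^2\\
&+(2a'+b)\Big(\frac{\eta^2}2+\frac{\eta^3}3-\frac12\eta\De\eta\Big)dx .
\end{split}
\end{equation}

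{\bf Step 3:} the term $bgp$. Since $\p_*(bg)=b\eta+b'g$, \eqref{eq:pt} gives
\begin{equation}\label{eq:III}
\frac d{dt}\int bgp\,dx=\int-2bp^2+2(bg)_r|\psi_r|^2+(b\eta+b'g)\Big(\eta+\frac{\eta^2}2-\frac12\De\eta\Big)dx .
\end{equation}

Now add \eqref{eq:I}, \eqref{eq:II} and \eqref{eq:III} with the coefficients $1$, $\frac32$ and $-\frac34$. The terms $a\eta_r|\psi_r|^2$, $bp^2$ and $b\eta^2$ cancel, and the terms with the factor $a'$ add up to $a'Q$. What remains is the integral of
\begin{align*}
&\Big(b''+\frac12a'''-\frac32(bg)_r\Big)|\psi_r|^2+\frac18b\eta^3-\frac38b(\eta\De\eta+\eta_r^2)\\
&\qquad-\frac34b'g\eta-\frac38b'g\eta^2+\frac38b'g\De\eta .
\end{align*}
Since $\eta\De\eta+\eta_r^2=\frac12\De(\eta^2)$, integration by parts gives \eqref{eq:vir}.
\end{proof}

We need a Hardy inequality for $g$. By \eqref{eq:basic}, $|g|\les1$. Let $\theta>0$ be smooth and nonincreasing on $(0,\infty)$, with $r\theta$ bounded. From $g_r=\eta-2g/r$ we get
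\[
(\theta r^2g^2)_r\le2\theta r^2(g\eta-g^2/r)\le\theta r^2(r\eta^2-g^2/r).
\]
Integrating over $(0,N)$ and letting $N\to\infty$ yields
\begin{equation}\label{eq:hardy}
\int r\theta\,\frac{g^2}{r^2}\,dx\le\int r\theta\,\eta^2dx .
\end{equation}
In particular $\norm{g/r}_2\le\norm\eta_2$. Put $e=|\psi_r|^2+\eta^2+\eta_r^2+g^2/r^2$. By \eqref{eq:basic}, \eqref{eq:Q} and $\norm u_\infty^2\les\norm{\De u}_2$, we have
\begin{equation}\label{eq:eQ}
\int e+|Q|\,dx\les1+\norm{\De u}_2^2,\qquad u\in K\cap X^1 .
\end{equation}
Next, $(bg)_r=b\eta+(b'-2b/r)g$ and $(b'g)_r=b'\eta+(rb''-2b')g/r$. Since $|r\eta|+|g|\les1$, it follows that
\begin{equation}\label{eq:R}
|R_a|\les\kappa_ae,\qquad\kappa_a:=|a'''|+\frac{|b|}r+\Big(1+\frac1r\Big)|b'|+(1+r)|b''| ,
\end{equation}
with a constant independent of $a$.

\begin{lem}[Positivity]\label{lem:pos}
Let $0<\e\le1$ and $a=a_\e:=r^2/(1+\e r)$. Then $\kappa_a\les\e+\min(\e r,1)$, and for every $u\in K\cap X^1$,
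\[
\int a'Q-\frac34b'g\eta\,dx\ge\frac3{40}\int a'\eta^2dx .
\]
\end{lem}

\begin{proof}
With $s=\e r$ we have
\begin{gather*}
a'=\frac{r(2+s)}{(1+s)^2},\qquad a''=\frac2{(1+s)^3},\qquad a'''=-\frac{6\e}{(1+s)^4},\\
b=\frac{rs}{(1+s)^2},\qquad b'=\frac{2s}{(1+s)^3},\qquad b''=\frac{2\e(1-2s)}{(1+s)^4}.
\end{gather*}
The bound on $\kappa_a$ follows. We use the first line of \eqref{eq:Q} where $\eta>0$ and the second where $\eta\le0$. With $\eta_+=\max(\eta,0)$ this gives the pointwise inequality
\[
Q\ge\frac38\eta^2-\frac32\eta_+\De\eta .
\]
As $\eta\in H^2(\R^3)$, the function $y=r\eta$ lies in $H^2(0,\infty)$, with $y(0)=0$ and $y''=r\De\eta$. Since $a'\ge0$ and $a'''\le0$,
\[
-\int a'\eta_+\De\eta\,dx=-4\pi\int_0^\infty a'y_+y''dr=4\pi\int_0^\infty a'(y_+')^2-\frac12a'''y_+^2\,dr\ge0 .
\]
Hence $\int a'Q\,dx\ge\frac38\int a'\eta^2dx$. On the other hand, since $(1+s)(2+s)\ge5s$,
\[
0\le\frac34\frac{rb'}{a'}=\frac{3s}{2(1+s)(2+s)}\le\frac3{10}.
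\]
The function $\theta=a'/r$ is decreasing, so the Cauchy-Schwarz inequality and \eqref{eq:hardy} give
\[
\frac34\int|b'g\eta|\,dx\le\frac3{10}\int a'\frac{|g|}r|\eta|\,dx\le\frac3{10}\int a'\eta^2dx .
\]
The lemma follows, as $\frac38-\frac3{10}=\frac3{40}$.
\end{proof}

\section{Invariant measures}\label{sec:inv}

This section is devoted to the following rigidity theorem.

\begin{thm}\label{thm:rigid}
The only Borel probability measure on $K$ which is invariant under all $\Phi_t$ is the Dirac mass at $u=0$.
\end{thm}

Fix an invariant probability measure $\mu$ and write $\av X=\int_KX(u)\,d\mu(u)$. The weak and the strong topology of the separable space $\dot H^1$ have the same Borel sets, so the functionals below are measurable. If $X$ is nonnegative or integrable, invariance and Fubini's theorem give
\begin{equation}\label{eq:inv}
\av X=\av{X\circ\Phi_1}=\Av{\int_0^1X\circ\Phi_t\,dt}.
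\end{equation}
In particular, if $X,X'\in L^1(\mu)$ and $X\circ\Phi_1-X=\int_0^1X'\circ\Phi_t\,dt$ almost everywhere, then $\av{X'}=0$.

\subsection{Regularity}

\begin{lem}\label{lem:reg}
We have $\av{\norm{\De u}_2^2}\les1$.
\end{lem}

\begin{proof}
By \eqref{eq:m}, \eqref{eq:inv} and Lemma \ref{lem:weight},
\begin{equation}\label{eq:avf}
\av{\norm{\jb xf}_2^2}\les\av{m^4}\les1 .
\end{equation}
Let $\omega(\rho)=\rho\jb\rho$ be the symbol of $H$. For $k\ge0$ and radial $v\in L^2$, define
\[
(S_kv)(y)=\int_0^\infty e^{iy\omega(\rho)}\rho\chi_k(\rho)\widehat v(\rho)\,\omega'(\rho)\,d\rho,\qquad y\in\R .
\]
Then $S_kH=-i\p_yS_k$. On the support of $\chi_k$ we have $\omega'\sim2^k$. Plancherel's theorem in the variable $\omega(\rho)$ therefore gives
\begin{equation}\label{eq:Sk}
\begin{split}
\norm{S_kv}_{L^2_y}^2&\sim2^k\norm{P_kv}_2^2,\\
\norm{yS_kv}_{L^2_y}^2&\sim\int|\p_\rho(\rho\chi_k\widehat v)|^2\frac{d\rho}{\omega'}
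\les2^{-k}\int_{|\xi|\sim2^k}|\widehat v|^2+|\na\widehat v|^2\,d\xi .
\end{split}
\end{equation}
Along a solution, $\beta=S_kw$ and $\gamma=S_kf$ satisfy the transport equation $\beta_t+\beta_y=i\gamma$. For $\zeta(y)=N\arctan(y/N)$ we get
\[
\frac d{dt}\int\zeta|\beta|^2dy=\int\zeta'|\beta|^2dy+2\re\int i\zeta\,\gamma\cdot\bar\beta\,dy .
\]
The functional $\int\zeta|\beta|^2dy$ is bounded on $K$, and the right side is $\mu$-integrable by \eqref{eq:avf}. So the right side has mean zero. Since $|\zeta|\le|y|$, this implies
\[
\Av{\int\zeta'|\beta|^2dy}\le2\av{\norm{y\gamma}_{L^2_y}^2}^{1/2}\av{\norm\beta_{L^2_y}^2}^{1/2}.
\]
As $N\to\infty$ we have $\zeta'\uparrow1$. The last factor is finite, so $\av{\norm\beta_{L^2_y}^2}\le4\av{\norm{y\gamma}_{L^2_y}^2}$. By \eqref{eq:Sk} and \eqref{eq:avf},
\[
\sum_{k\ge0}2^{2k}\av{\norm{P_kw}_2^2}\les\av{\norm{\jb xf}_2^2}\les1 .
\]
As $\norm w_2\les1$ and $\re w_j=Du_j$, the lemma follows.
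\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
By Lemma \ref{lem:reg}, $\mu$ is concentrated on $K\cap X^1$. By \eqref{eq:eQ}, the functions $e$ and $Q$ are integrable for $dx\,d\mu$. If $a$ has bounded support, then \eqref{eq:basic} and $|\eta p|\le|W||\psi_r|$ give $|M_a(u)|\le C_a(1+\norm{\De u}_2)$. Thus $M_a\in L^1(\mu)$, and Lemma \ref{lem:vir} implies
\begin{equation}\label{eq:avvir}
\Av{\int a'Q-\frac34b'g\eta+R_a\,dx}=0 .
\end{equation}

This identity extends to $a=a_\e$. To see it, fix $\e$ and a smooth cutoff $\chi$ of bounded support which equals $1$ on $[0,1]$, and take $a=\chi(r/N)a_\e$. For $r\ge1$ and $0\le j\le3$ we have $|\p_r^ja|\le C_\e r^{1-j}$, uniformly in $N\ge1$. Hence $a'$, $rb'$ and $\kappa_a$ are bounded uniformly in $r$ and $N$. By \eqref{eq:R}, the integrand in \eqref{eq:avvir} is dominated by $C_\e(|Q|+e)$, and we may let $N\to\infty$.

Now Lemma \ref{lem:pos} and \eqref{eq:R} give
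\[
\Av{\int a_\e'\eta^2dx}\les\Av{\int\big(\e+\min(\e r,1)\big)e\,dx}
\]
with a constant independent of $\e$. As $\e\downarrow0$, the right side tends to $0$ by dominated convergence, while $a_\e'\uparrow2r$. Therefore $\eta=0$ for $\mu$-almost every $u$.

By invariance, for almost every initial datum we have $\eta(t)=0$ for all rational $t$, hence for all $t$. Then $p=-g_t/2=0$ by \eqref{eq:pt}. Since $|\psi|=1$ and $|\psi|^2|\psi_r|^2=p^2+\eta_r^2/4$, we get $\na u=0$, that is, $u=0$. \qed

\section{Proof of the main theorems}\label{sec:proof}

By the symmetry $u(t)\mapsto\bar u(-t)$, it is enough to consider positive times.

\subsection{Global space-time bound}
We first turn Theorem \ref{thm:rigid} into a statement about individual solutions.

\begin{lem}\label{lem:quiet}
For all $\nu>0$ and $L\ge1$ there is $L_*=L_*(E_0,\nu,L)$ with the following property. For every solution in $K$, each closed time interval of length $L_*$ contains a point $t_0$ such that $\norm w_{L^3_{[t_0,t_0+L]}}\le\nu$.
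\end{lem}

\begin{proof}
Let $u^{(n)}$ be solutions with $u^{(n)}(0)\wto0$ in $K$. By Lemma \ref{lem:weak}, $w^{(n)}(t)\wto0$ in $L^2$ for every $t$. The embedding $H^1_\rad\subset L^3$ is compact \cite{Strauss}, so $\norm{P_kw^{(n)}(t)}_3\to0$ for each $k$ and $t$. By dominated convergence, $\norm{P_kw^{(n)}}_{L^3_{[0,L]}}\to0$. Moreover, \eqref{eq:duh}, Lemma \ref{lem:lin} and \eqref{eq:locw} give
\[
\norm{P_kw^{(n)}}_{L^3_{[0,L]}}\le C_L2^{-|k|/8}.
\]
Hence $\norm{w^{(n)}}_{L^3_{[0,L]}}\to0$. Since $K$ is metrizable, there is an open neighbourhood $O$ of $0$ in $K$ such that $u(t_0)\in O$ implies $\norm w_{L^3_{[t_0,t_0+L]}}\le\nu$.

If the lemma fails, then after time translation there are solutions $u^{(n)}$ which stay in the compact set $K\setminus O$ for $0\le t\le n$. We apply the argument of Krylov and Bogoliubov \cite{KB}. Define probability measures $\mu_n$ by
\[
\int X\,d\mu_n=\frac1n\int_0^nX(u^{(n)}(t))\,dt,\qquad X\in C(K).
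\]
A subsequence converges weakly to a probability measure $\mu$ supported in $K\setminus O$. For $X\in C(K)$ the function $X\circ\Phi_s$ is continuous, and
\[
\Big|\int(X\circ\Phi_s-X)\,d\mu_n\Big|\le\frac{2|s|}n\sup|X|.
\]
So $\mu$ is invariant, which contradicts Theorem \ref{thm:rigid}.
\end{proof}

The next lemma shows that the distant past has little influence.

\begin{lem}\label{lem:past}
For every $\nu>0$ there is $L=L(E_0,\nu)\ge1$ such that, for every solution in $K$ and every $t_0\ge0$, the function
\[
Y(t)=i\int_0^{t_0}e^{-i(t-s)H}f(s)\,ds
\]
satisfies $\norm Y_{L^3_{[t_0+L,\infty)}}\le\nu$.
\end{lem}

\begin{proof}
By \eqref{eq:duh}, $Y(t)=e^{-i(t-t_0)H}w(t_0)-e^{-itH}w(0)$ is a radial linear solution with $\norm{Y(t)}_2\les1$. Thus \eqref{eq:str} applies to it. For $t\ge t_0+L$, \eqref{eq:disp}, Lemma \ref{lem:weight} and \eqref{eq:m} give
\[
\norm{P_kY(t)}_\infty\le C_k\int_0^{t_0}(t-s)^{-3/2}m(u(s))\,ds\le C_k'L^{-1/2}.
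\]
Interpolating with the $L^{20/7}$ bound, we obtain
\[
\norm Y_{L^3_{[t_0+L,\infty)}}\les\sum_{k\in\Z}\min\big(2^{-|k|/8},C_k''L^{-1/42}\big).
\]
The constants depend only on $k$ and $E_0$, and the sum tends to $0$ as $L\to\infty$.
\end{proof}

Now we prove \eqref{eq:bound}. By \eqref{eq:inh} and \eqref{eq:f} there is $C_0=C_0(E_0)$ such that
\begin{equation}\label{eq:quad}
\Big\|\int_{t_0}^te^{-i(t-s)H}f(s)\,ds\Big\|_{L^\infty(I;L^2)\cap L^3_I}\le C_0\norm w_{L^3_I}^2,\qquad t_0\in I .
\end{equation}
Fix $0<\nu<1/(12C_0)$. Choose $L$ by Lemma \ref{lem:past} and then $L_*$ by Lemma \ref{lem:quiet}. All three numbers depend only on $E_0$. By \eqref{eq:str} we can divide $[0,\infty)$ into $O(1+\nu^{-3})$ intervals $I=[t_-,t_+)$ such that $\norm{e^{-itH}w(0)}_{L^3_I}\le\nu$. It suffices to bound $\norm w_{L^3_I}$ on each of them.

If $|I|\le L_*+L$, we use \eqref{eq:locw}. Otherwise choose $t_0\in[t_-,t_-+L_*]$ with $\norm w_{L^3_{[t_0,t_0+L]}}\le\nu$. On $[t_0+L,t_+)$ we write
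\[
w(t)=e^{-itH}w(0)+Y(t)+i\int_{t_0}^te^{-i(t-s)H}f(s)\,ds .
\]
The function $X(t)=\norm w_{L^3_{[t_0,t]}}$ is finite and continuous by \eqref{eq:locw}, and $X(t_0)=0$. By Lemma \ref{lem:past} and \eqref{eq:quad},
\[
X(t)\le3\nu+C_0X(t)^2,\qquad t_0\le t<t_+ .
\]
Our choice of $\nu$ excludes the value $X(t)=6\nu$. So $X<6\nu$ on $[t_0,t_+)$. On $[t_-,t_0]$ we use \eqref{eq:locw} again. Summing over the intervals, we get
\begin{equation}\label{eq:global}
\norm w_{L^3_{[0,\infty)}}\le C(E_0).
\end{equation}
In view of \eqref{eq:w3}, this proves \eqref{eq:bound}.

\subsection{Proof of Theorem \ref{thm:main}}
It remains to compare $w$ with $z=T(u)$. Let
\[
Jz=(Dz,-i\jb Dz).
\]
The operator $J$ commutes with $e^{-itH}$, and $\norm{Jz}_2\sim\norm z_{H^1}$. From the definition of $\dot u$ we have
\[
\dot u_1=-\De u_2+\eta u_2,\qquad-\dot u_2=(2-\De)\re z+u_1^2+\eta u_1 .
\]
Using also $2(2-\De)^{-1}=1-U^2$, we find
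\begin{equation}\label{eq:wz}
\begin{split}
w-Jz&=\jb D^{-1}\big(-U(u_2^2)+i\eta u_2,\ -iu_1^2-i\eta u_1\big),\\
Du_1&=D\re z-\jb D^{-1}U(u_2^2),\\
\eta&=2\re z+u_1^2+U^2(u_2^2).
\end{split}
\end{equation}
By \eqref{eq:prod}, every $u\in\dot H^1$ satisfies
\begin{equation}\label{eq:Uu}
\norm{U(u_2^2)}_2\sim\norm{\na(u_2^2)}_{H^{-1}}\les\norm{u_2}_{L^3+L^\infty}\norm{\na u_2}_2 .
\end{equation}
For $u\in K$ we have $u_1=(\eta-|u|^2)/2\in L^3\cap L^6$. So $u_1^2\in L^2$, and \eqref{eq:wz} shows that $z$ is bounded in $H^1$.

\begin{lem}\label{lem:T}
As $u\wto0$ in $K$, we have
\[
\norm{u_1^2}_2\to0,\qquad\norm{w-JT(u)}_2\to0,\qquad E(u)-\norm{\jb DT(u)}_2^2\to0 .
\]
\end{lem}

\begin{proof}
We have $u\to0$ in $L^4_{\rm loc}$ and $|u|\les r^{-1/2}$. Hence $u\to0$ in $L^3+L^\infty$. By \eqref{eq:prod} and \eqref{eq:Uu}, $\eta u\to0$ in $H^{-1}$ and $U(u_2^2)\to0$ in $L^2$. Next, $u_1^2\les\eta^2+|u|^4$ and \eqref{eq:basic} give $\norm{u_1^2}_{L^2(r>N)}\les N^{-1/2}$ for $N\ge1$. So $u_1^2\to0$ in $L^2$. The other two claims follow from \eqref{eq:wz} and
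\[
\norm{\jb Dz}_2^2=\norm{\na\re z}_2^2+2\norm{\re z}_2^2+\norm{\na u_2}_2^2 .\qedhere
\]
\end{proof}

Let $u$ be a solution in $K$. By \eqref{eq:duh}, \eqref{eq:quad} and \eqref{eq:global}, $e^{itH}w(t)$ converges in $L^2$ as $t\to\infty$. Since $e^{-itH}$ tends weakly to zero, we get $w(t)\wto0$, and so $u(t)\wto0$ in $K$. By Lemma \ref{lem:T}, $Je^{itH}T(u(t))$ converges in $L^2$ as well. Hence $e^{itH}T(u(t))$ converges in $H^1$ to some radial $\phi_+$, and
\begin{equation}\label{eq:wplus}
\lim_{t\to\infty}e^{itH}w(t)=J\phi_+\quad\text{in }L^2 .
\end{equation}
The last assertion of Lemma \ref{lem:T} gives $E(u_0)=\norm{\jb D\phi_+}_2^2$. This proves Theorem \ref{thm:main}. \qed

\subsection{Proof of Theorem \ref{thm:wave}}
Let $u,\wt u$ be solutions in $K$. For $t_0\in I$, Lemma \ref{lem:lin} and \eqref{eq:f} give
\[
\norm{\de w}_{L^\infty(I;L^2)\cap L^3_I}\les\norm{\de w(t_0)}_2+(\lambda+\lambda^2)\norm{\de w}_{L^\infty(I;L^2)\cap L^3_I},
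\]
where $\lambda=\norm w_{L^3_I}+\norm{\wt w}_{L^3_I}$. By \eqref{eq:global}, we can divide $[0,\infty)$ into at most $C(E_0)$ intervals on which the last term is absorbed by the left side. As $t_0\in I$ is arbitrary, we obtain $\norm{\de w(t)}_2\sim\norm{\de w(0)}_2$ uniformly in $t\ge0$. Letting $t\to\infty$ and using \eqref{eq:wplus} and \eqref{eq:dist}, we get \eqref{eq:bilip}. In particular $\Omega_+$ is injective.

To prove surjectivity, let $\phi\in H^1_\rad$ and $z(t)=e^{-itH}\phi$. Define $v(t)=v_1+iv_2=T^{-1}(z(t))$ by
\[
v_2=U^{-1}\im z,\qquad v_1=\re z-(2-\De)^{-1}v_2^2 .
\]
Then $v_2$ is bounded in $\dot H^1$. By \eqref{eq:Uu}, $v_1$ is bounded in $\dot H^1\cap L^3\subset L^4$. The last line of \eqref{eq:wz} shows that $\eta(v)$ is bounded in $L^2$. So $v(t)\in K$ for all $t$, if $E_0$ is chosen large enough. As $t\to\infty$ we have $z(t)\wto0$ in $H^1$. Hence $v_2\wto0$ in $\dot H^1$ and $v_2^2\wto0$ in $L^3$, and therefore $v(t)\wto0$ in $K$. By Lemma \ref{lem:T},
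\begin{equation}\label{eq:v}
\norm{w(v(t))-e^{-itH}J\phi}_2\to0 .
\end{equation}

Let $u^{(n)}$ be the solution with $u^{(n)}(n)=v(n)$. By \eqref{eq:v} and \eqref{eq:str}, the norm of $e^{-i(t-n)H}w^{(n)}(n)$ in $L^3_{[n,\infty)}$ tends to $0$. The continuity argument based on \eqref{eq:quad} then gives $\norm{w^{(n)}}_{L^3_{[n,\infty)}}\to0$. By \eqref{eq:quad} and \eqref{eq:wplus},
\[
\norm{J\Omega_+u^{(n)}(0)-e^{inH}w^{(n)}(n)}_2\to0 .
\]
With \eqref{eq:v}, this means that $\Omega_+u^{(n)}(0)\to\phi$ in $H^1$. By \eqref{eq:bilip}, $u^{(n)}(0)$ is a Cauchy sequence in $\E_\rad$, and its limit $u_0$ satisfies $\Omega_+u_0=\phi$. This proves Theorem \ref{thm:wave}. \qed

\medskip

Finally, \eqref{eq:wplus}, \eqref{eq:v} and \eqref{eq:dist} give $d_\E(u(t),T^{-1}(e^{-itH}\phi_+))\to0$, and Lemma \ref{lem:T} gives $\norm{u_1(t)^2}_2\to0$. These are the assertions of Remark \ref{rem:intro}.

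\end{document}
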